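\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Or}{O}

\title{On the rank of reflective Lorentzian lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $L$ be an integral Lorentzian lattice and $P$ a chamber for its reflection group. We show that if $L$ has rank at least $27$, then no nonzero vector has a finite orbit under the symmetry group of $P$. Conway's lattice $\II_{25,1}$ therefore has the largest rank of any reflective lattice in Nikulin's sense. In particular, the largest rank of an even hyperbolic lattice with nontrivial exceptional lattice is $26$. This answers a question of Grabbel, Martin, Mezzedimi, Raitz von Frentz, and Schmidt, who proved the upper bound $45$. The proof weighs the cusps of $L$ with the mass formula.
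\end{abstract}


\section{Introduction}\label{sec:intro}

Let $L$ be an integral lattice of signature $(n,1)$ and $\Or^+(L)$ the group of its isometries that preserve the future cone. This group acts on hyperbolic $n$-space with finite covolume. Its reflections generate a normal subgroup $W(L)$, whose mirrors cut hyperbolic space into chambers. Following Nikulin \cite{Nikulin00}, one calls $L$ \emph{reflective} if some nonzero vector has a finite orbit under the stabilizer of a chamber. Such a vector is a \emph{generalized Weyl vector}. It may be timelike, isotropic, or spacelike, and this leads to the elliptic, parabolic, and hyperbolic types. Our main result rules out all three types above rank $26$, for any choice of reflection group.

\begin{thm}\label{thm:main}
Let $L$ be an integral lattice of signature $(n,1)$ with $n \geq 26$. Let $\Gam$ be a subgroup of finite index in $\Or^+(L)$, let $W$ be a normal subgroup of $\Gam$ generated by reflections, and let $P$ be a chamber of $W$. Then every nonzero vector of $L$ has an infinite orbit under the stabilizer of $P$ in $\Gam$.
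\end{thm}

This is sharp, since Conway showed that the symmetry group of a chamber of $\II_{25,1}$ fixes an isotropic vector \cite{Conway}.

The elliptic type is the case in which the chamber has finite volume. There Vinberg proved that $n < 30$ \cite{Vinberg}, and Esselmann found the optimal bound $n \leq 21$ \cite{Esselmann}. Nikulin proved finiteness theorems for the other types in each fixed rank \cite{Nikulin96, Nikulin00}, and Borcherds related many of the known examples to reflective modular forms \cite{Borcherds00}.

More is known when $L$ is even and $W$ is generated by the reflections in vectors of norm $2$, which is the case relevant to K3 surfaces. The vectors with finite orbit then form the \emph{exceptional lattice} of $L$ \cite{Nikulin14}. Brandhorst and Mezzedimi classified the lattices of parabolic type for this group and found that their rank is at most $26$ \cite{BM}. To include the hyperbolic type, Grabbel, Martin, Mezzedimi, Raitz von Frentz, and Schmidt recently proved that the exceptional lattice vanishes in rank at least $46$, and they asked for the largest rank in which it can be nonzero \cite{GMMRS}. Theorem \ref{thm:main} gives the answer.

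\begin{cor}\label{cor:exceptional}
The largest rank of an even hyperbolic lattice with nontrivial exceptional lattice is $26$.
\end{cor}

By a theorem of Yu, in the form stated in \cite[\S1.2]{GMMRS}, it follows that every even hyperbolic lattice of rank at least $27$ has a symmetry of maximal Salem degree. Theorem \ref{thm:main} also applies to the root data of Lorentzian Kac--Moody algebras in the sense of Gritsenko and Nikulin \cite{GN}. It shows that none has larger rank than the fake monster Lie algebra.

\begin{cor}\label{cor:KM}
Let $\Pi \subset L$ be a nonempty system of simple roots for a reflection group $W < \Or^+(L)$, and let $H$ be the stabilizer of $\Pi$ in $\Or^+(L)$. Suppose that $W \rtimes H$ has finite index in $\Or^+(L)$ and that some $\rho \in L \otimes \Q$ satisfies $(\rho, s) = -(s,s)/2$ for all $s \in \Pi$. Then $L$ has rank at most $26$.
\end{cor}

Indeed, assume $n \geq 26$. The span of $\Pi$ is invariant under $W \rtimes H$, so it is all of $L \otimes \Q$ by Borel density. Then $\rho$ is unique, hence fixed by $H$, which contradicts the theorem.

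Our starting point is Stover's work on the ends of arithmetic rank one spaces \cite{Stover}. He identifies the cusps with the classes of a definite group of smaller rank and then controls those classes with a mass formula. Here the classes are those in a genus of definite lattices $K$ of rank $n-1$, and we use the mass to put a probability measure on the cusps. Call a cusp \emph{full} if the roots of $K$ span $K \otimes \Q$. A generalized Weyl vector is orthogonal to every cusp of the chamber that is not full, as Nikulin observed \cite{Nikulin14}. The new step is to show that, if $K$ has a simple enough root system, then nearly half of its Kneser neighbors must be full. Since the neighbor relation preserves mass, full cusps have to be common. The mass formula says that they are rare.

We set up this dictionary in \S\ref{sec:cusps} and prove the inequality coming from neighbors, Proposition \ref{prop:inequality}, in \S\ref{sec:neighbors}. In \S\ref{sec:mass} we contradict it for all but three lattices, using Siegel averages of small root configurations in the spirit of \cite{King}. The last three lattices are treated in \S\ref{sec:leech}.


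\section{Lorentzian lattices and their cusps}\label{sec:cusps}

We write $Q(z) = (z,z)/2$ and call $(z,z)$ the norm of $z$. A \emph{root} of an even lattice $M$ is a primitive vector $r$ with $Q(r) > 0$ whose \emph{coroot} $r^\vee = r/Q(r)$ lies in the dual lattice $M^*$. The corresponding reflection is $z \mapsto z - (z, r^\vee) r$. Let $U$ be the even lattice with isotropic basis $e, f$ and $(e,f) = -1$.

\subsection{Choosing the lattice}

The following reduction is a form of Watson's transformation \cite{Watson}.

\begin{lem}\label{lem:reduce}
It suffices to prove Theorem \ref{thm:main} when $\Gam = \Or^+(L)$, $W = W(L)$, and $L = U \oplus K$, where $K$ is even and the bilinear form on $K/pK$ has rank at least $12$ for every prime $p$.
\end{lem}

\begin{proof}
Consider all $\Or^+(L)$-invariant lattices in $L \otimes \Q$ that are even for some positive rational multiple of the form. Choose one, $M$, whose determinant is least in absolute value. Then $\Gam$ has finite index in $\Or^+(M)$ and $W \subseteq W(M)$. Take a chamber $P' \subseteq P$ of $W(M)$. An element of $\Gam$ that preserves $P'$ also preserves $P$, so the theorem for $M$ implies the theorem for $L$.

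Let $u_p$ be the rank of the form on $M/pM$, and give
\[
M' = \{ z \in M \cap pM^* : Q(z) \in p\Z \}
\]
the form $Q/p$. This is another invariant even lattice. Its index in $M$ is $p^{u_p}$ if $p$ is odd and at most $2^{u_2+1}$ if $p = 2$. Since $\det M' = p^{-(n+1)} [M : M']^2 \det M$, minimality gives $u_p \geq 27/2$ for odd $p$ and $u_2 \geq 25/2$. The form mod $2$ is alternating, so $u_2$ is even. Thus $u_p \geq 14$ for all $p$, and $M = U \oplus K$ by \cite[Cor.~1.13.5]{Nikulin79}.
\end{proof}

From now on $L$, $\Gam$, and $W$ are as in Lemma \ref{lem:reduce}. Set
\[
m = n - 1 \geq 25, \qquad \mc A = K^*/K, \qquad D = \# \mc A,
\]
and let $u \geq 12$ be the least rank of the form on $K/pK$ as $p$ varies. We regard $P$ as the closed cone of future vectors $z$ with $(z,s) \leq 0$ for all simple roots $s$. Let $H$ be its stabilizer in $\Gam$, and let $E \subseteq L \otimes \Q$ be the $H$-invariant subspace of vectors with finite $H$-orbit. We must show that $E = 0$.

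\subsection{Cusps}

In this paper a \emph{cusp} is a future isotropic vector $e \in L$ with $(e, L) = \Z$. Each cusp lies in a copy of $U$ whose orthogonal complement is isometric to $K_e = e^\perp / \Z e$. The lattice $L$ is unique in its genus \cite[\S1.13]{Nikulin79}, so $e \mapsto K_e$ is a bijection from the $\Gam$-orbits of cusps to the classes in the genus of $K$. We give each class $K'$ a probability proportional to $1/\#\Or(K')$. All probabilities and means refer to this measure, and $K$ will also denote a variable member of the genus.

Fix a cusp $e$ and a splitting $L = (\Z e + \Z f) \oplus K$. Every isotropic line other than $\R e$ contains a unique vector $f + y + Q(y) e$ with $y \in K \otimes \R$. We call $y$ its \emph{position}. Pairing with this vector turns $\bar v + c e \in e^\perp$ into the affine function $y \mapsto (\bar v, y) - c$. The stabilizer of $e$ in $\Gam$ is $K \rtimes \Or(K)$, where $k \in K$ acts by
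\[
t_k(e) = e, \qquad t_k(f) = f + k + Q(k) e, \qquad t_k(x) = x + (x,k) e \quad (x \in K).
\]
On positions, $t_k$ is translation by $k$.

\subsection{The chamber near a cusp}

Let $R$ be the set of roots of $K$. We say that $K$, or $e$, is \emph{full} if $R$ has rank $m$. The coroots of $L$ orthogonal to $e$ are the vectors $r^\vee + je$ with $r \in R$ and $j \in \Z$. Their reflections generate an affine Weyl group $W_e$ with mirrors $(y, r^\vee) \in \Z$.

A small horoball at $e$ meets no other mirrors, so the chambers that contain $e$ correspond to the alcoves of $W_e$. Suppose that $e \in P$, which can be arranged by applying an element of $W$. Let $C$ be the closed alcove corresponding to $P$. It is the product of $R^\perp$ with one simplex for each irreducible component of $R$, and its walls are given by the simple roots orthogonal to $e$.

For $k \in K$ there is a unique $\tau_k \in W_e t_k$ that preserves $C$, and it lies in $H$. For a component of type $A_1$ with root $r$, the element $\tau_k$ exchanges the two walls exactly when $(k, r^\vee)$ is odd. For a component of type $A_2$, it rotates the triangle according to the class of the projection of $k$ in the weight lattice modulo the root lattice.

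\begin{lem}[cf.\ {\cite[\S4]{Nikulin14}}]\label{lem:nikulin}
If $e \in P$ is not full, then $E \subseteq \Q e + \Q R$. In particular, $E$ is orthogonal to $e$.
\end{lem}

\begin{proof}
Let $v = af + \bar v + ce \in E$ with $\bar v \in K \otimes \Q$, and let $k \in K$ be nonzero and orthogonal to $R$. Then $t_k = \tau_k \in H$, so after replacing $k$ by a multiple we have
\[
0 = t_k(v) - v = ak + \big( aQ(k) + (\bar v, k) \big) e .
\]
Hence $a = 0$ and $(\bar v, k) = 0$.
\end{proof}


\section{Neighboring cusps}\label{sec:neighbors}

Two cusps $e$ and $e'$ are \emph{neighbors} if $(e,e') = -2$ and $e - e' \notin 2L^*$. This is the Lorentzian form of Kneser's relation \cite{Kneser, Borcherds85}. In the coordinates above, the neighbors of $e$ are the vectors
\[
e_x = 2f + x + \tfrac12 Q(x) e, \qquad x \in K, \quad x \notin 2K^*, \quad Q(x) \in 2\Z .
\]
We call such an $x$, and its class in $K/2K$, \emph{admissible}. The position of $e_x$ is $x/2$, and $t_k(e_x) = e_{x + 2k}$. The number $\nu$ of admissible classes depends only on the genus. When $e \in P$, let $e[x]$ be the image of $e_x$ under $W_e$ whose position lies in $C$.

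\begin{lem}\label{lem:inP}
Let $e \in P$ and let $x$ be admissible. If $x + 2K$ contains no vector of norm $4$, then $e[x] \in P$.
\end{lem}

\begin{proof}
The hypothesis is preserved by $W_e$, so we may assume that $e[x] = e_x$. Suppose that $(e_x, s) > 0$ for a simple root $s$. Then $s$ is not orthogonal to $e$, so $h = -(s,e)$ is a positive multiple of $Q(s)$. The reflection of $e_x$ in $s$ is a cusp $e''$, and
\[
0 \leq -(e'', e) = 2 - (e_x, s^\vee) h .
\]
Thus $h \leq 2$. If $h = 2$, then $(e_x, s^\vee) = 1$ and $e'' = e$. This gives $s = e_x - e$ and $Q(s) = 2$, so $e_x - e \in 2L^*$, which is impossible for neighbors. If $h = 1$, then $s = f + z + (Q(z) - 1) e$ for some $z \in K$, and
\[
(e_x, s) = 2 - \tfrac12 Q(x - 2z).
\]
As $Q(x - 2z)$ is even and positive, it equals $2$. This contradicts the hypothesis.
\end{proof}

We call $K$ \emph{sparse} if $R$ has rank at most one, or if all of the following hold:
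\begin{enumerate}
\item[(i)] $K$ is not full;
\item[(ii)] every root $r$ has norm $2$ and satisfies $r/2 \notin K^*$;
\item[(iii)] every component of $R$ has type $A_1$ or $A_2$;
\item[(iv)] $K^*$ contains no vector $\omega + \omega'$, where $\omega$ and $\omega'$ are minimal vectors in the weight lattices of two distinct components of type $A_2$.
\end{enumerate}
The next lemma is where the existence of a generalized Weyl vector is used.

\begin{lem}\label{lem:half}
Suppose that $E \neq 0$, that $e \in P$, and that $K = K_e$ is sparse. Then there are $\lambda \in K^* \smallsetminus 2K^*$ and $\delta \in \{0,1\}$ such that $e[x]$ is not orthogonal to $E$ for any admissible $x$ with $(x, \lambda) \equiv \delta \pmod 2$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:nikulin}, $E$ is a space of affine functions on $C$ that are constant along $R^\perp$. We must show that they do not all vanish at the position of $e[x]$. If $e \in E$, then any $\lambda$ will do, so assume that $e \notin E$. Then $R$ is nonempty.

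First let $R = \{\pm r\}$. A nonzero element of $E$ has at most one zero on the segment underlying $C$. Let $\lambda$ be primitive in $K^*$ and a positive multiple of $r$. Since $(r, r^\vee) = 2$, we have $r^\vee = \lambda$ or $r^\vee = 2\lambda$. In the first case, the parity of $(x, \lambda)$ determines whether $e[x]$ lies over the midpoint or over an endpoint. In the second case, $e[x]$ lies over an endpoint and the parity determines which one. In both cases one parity avoids the zero.

Now assume (i)--(iv), and let $K$ act on $\C e + \C R$ through the $\tau_k$. This space is the direct sum of $\C e$, one eigenline for each component of type $A_1$, and two eigenlines for each component of type $A_2$. In barycentric coordinates the eigenfunctions are
\[
b_0 - b_1 \qquad \textrm{and} \qquad b_0 + \zeta b_1 + \zeta^2 b_2,
\]
where $\zeta$ is a primitive cube root of unity. Each vanishes only over the barycenter of its simplex. The characters are $k \mapsto \exp(2\pi i (k, \omega))$, where $\omega$ is a minimal vector in the weight lattice of the component.

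These characters are nontrivial and distinct. For type $A_1$, nontriviality is part of (ii), and a coincidence would put some $(r + r')/2$ in $K^*$ and make $r + r'$ a root of norm $4$. For type $A_2$, if $\omega \in K^*$ then $3\omega$ would be a root of norm $6$. So these characters have order $3$, and coincidences between different components are excluded by (iv).

It follows that $E \otimes \C$ contains one of the eigenfunctions. If it belongs to a component $\{\pm r\}$, take $\lambda = r$ and $\delta = 0$, so that $e[x]$ lies over an endpoint. If it belongs to a component of type $A_2$, any $\lambda$ will do. Indeed, the position of $e[x]$ lies in $\frac12 K$, whereas the barycenter pairs with a root of that component to give $\pm \frac13$ modulo $\Z$.
\end{proof}

\begin{lem}\label{lem:count}
We have $\nu \geq 0.98 \cdot 2^{m-1}$. For any $\lambda \in K^* \smallsetminus 2K^*$ and any $\delta$, at least $\frac{10}{21} \nu$ admissible classes satisfy $(x, \lambda) \equiv \delta \pmod 2$.
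\end{lem}

\begin{proof}
The radical of the form on $K/2K$ is the image of $K \cap 2K^*$, and it has at most $2^{m-12}$ elements. For any linear form $l$, the Gauss sum $\sum_x (-1)^{Q(x) + l(x)}$ therefore has absolute value at most $2^{m-6}$. Hence
\[
2^{m-1} (1 - 2^{-6} - 2^{-11}) \leq \nu \leq 2^{m-1} (1 + 2^{-6}).
\]
Since $(x, \lambda)$ is a nonzero linear form mod $2$, at least $2^{m-2}(1 - 2^{-5} - 2^{-10})$ admissible classes have the prescribed parity. The lemma follows.
\end{proof}

Let $g$ be the probability that $K$ is sparse and $\theta$ the probability that it is full. Let $\eps \nu$ be the mean number of pairs $\pm x$ of vectors of norm $4$ in $K$.

\begin{prop}\label{prop:inequality}
If $E \neq 0$, then $g \leq 2.1 (\theta + \eps)$.
\end{prop}

\begin{proof}
Give each $\Gam$-orbit of ordered pairs of neighbors $(e, e')$ the reciprocal of the order of its stabilizer as weight. The translations $t_k$ act freely on the neighbors of $e$, with quotient the set of admissible classes. So the orbits with $K_e \cong K$ have total weight $\nu / \#\Or(K)$, and each admissible class contributes $1/\#\Or(K)$. Normalize the total weight to be $1$. Since the relation is symmetric, the pairs in which $e'$ is full have weight $\theta$.

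Now let $e$ be sparse, and move it into $P$. By Lemmas \ref{lem:half} and \ref{lem:count}, there are at least $\frac{10}{21}\nu$ admissible classes $x$ for which $e[x]$ is not orthogonal to $E$. Discard those that contain a vector of norm $4$. For the others, $e[x] \in P$ by Lemma \ref{lem:inP}, so $e[x]$ is full by Lemma \ref{lem:nikulin}, and hence so is $e_x$. Averaging over $K$ gives $\frac{10}{21} g - \eps \leq \theta$.
\end{proof}


\section{Mass estimates}\label{sec:mass}

We now show that Proposition \ref{prop:inequality} is almost never satisfied.

\begin{thm}\label{thm:mass}
If $E \neq 0$, then $m = 25$ and $D \in \{2, 4, 6\}$.
\end{thm}

Let $V_i = 2\pi^{i/2}/\Gamma(i/2)$ be the area of the unit sphere in $\R^i$. Rounded up, the values we need are as follows.
\[
\begin{array}{c|cccccc}
i & 23 & 24 & 25 & 26 & 27 & 28 \\ \hline
V_i & .087646 & .046310 & .023944 & .012124 & .0060176 & .0029299
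\end{array}
\]
We also have $V_{i+1}/V_i \leq \sqrt{2\pi/(i-1)} < 0.54$ for $i \geq 23$. This makes each function of $m$ that we evaluate below decreasing for $m \geq 25$. Write $\mc A[a]$ for the $a$-torsion subgroup of $\mc A$.

\begin{lem}\label{lem:siegel}
Suppose that $j = 1$, or that $j \leq 3$ and $u \geq 18$. Let $G$ be a positive definite rational $j \times j$ matrix and $a_1, \dots, a_j$ positive integers. The mean number of $j$-tuples in $K^*$ with Gram matrix $G$ and $a_i x_i \in K$ for all $i$ is at most
\[
1.02 \, V_m \cdots V_{m-j+1} \, (\det G)^{(m-j-1)/2} \, D^{-j/2} \prod_{i=1}^j \# \mc A[a_i].
\]
\end{lem}

\begin{proof}
By Siegel's theorem with congruence conditions \cite{Siegel, Weil}, the mean is a sum, over the allowed cosets of $K^j$, of the quantities
\[
V_m \cdots V_{m-j+1} \, (\det G)^{(m-j-1)/2} \, D^{-j/2} \prod_p \alpha_p .
\]
Here $\alpha_p$ is the density at $G$ of the distribution of the Gram matrix of a random element of the $p$-adic coset. It is taken with respect to the Haar measure that gives volume one to the symmetric matrices over $\Z_p$ with diagonal in $2\Z_p$.

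Write $K \otimes \Z_p = K_0 \oplus K_1$ with $K_0$ unimodular of rank at least $u$. The coset imposes no condition on the components in $K_0$. Fixing the components in $K_1^*$, we see that $\alpha_p$ is at most the maximum of the corresponding density for $K_0$. The Fourier coefficients of that density are Gauss sums indexed by the symmetric $j \times j$ matrices $T$ over $\Q_p/\Z_p$. The one indexed by $T$ has absolute value at most $\iota(T)^{-u/2}$, where $\iota(T)$ is the index in $\Z_p^j$ of the kernel of $T$. With $t = u/2$, the evaluation of the Siegel series of the zero matrix \cite[\S13]{Shimura} gives
\[
\alpha_p \leq \sum_T \iota(T)^{-t} = \frac{1 - p^{-t}}{1 - p^{j-t}} \prod_{i=1}^{\lfloor j/2 \rfloor} \frac{1 - p^{2i - 2t}}{1 - p^{2j - 2i + 1 - 2t}} .
\]
The product over $p$ is at most $\zeta(5)/\zeta(6)$ if $j = 1$, since $t \geq 6$. It is at most $\zeta(6)\zeta(13)$ if $j \leq 3$ and $t \geq 9$. Both numbers are less than $1.02$.
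\end{proof}

Lemmas \ref{lem:count} and \ref{lem:siegel} give
\begin{equation}\label{eq:eps}
\eps \leq \frac{1.02 \, V_m \, 2^{m-3}}{0.98 \cdot 2^{m-1}} < 0.007 .
\end{equation}
A root with $Q(r) = a$ has a coroot of norm $2/a$ whose class lies in $\mc A[a]$. The mean number of pairs $\pm r$ of such roots is therefore at most
\begin{equation}\label{eq:roots}
c_m \, a^{1 - m/2} \, \# \mc A[a] \, D^{-1/2}, \qquad \textrm{where} \quad c_m = 1.02 \, V_m \, 2^{m/2 - 2} \leq 35.37 .
\end{equation}
We prove Theorem \ref{thm:mass} separately for large and small determinant. In both cases we assume that $E \neq 0$.

\begin{proof}[Proof of Theorem \ref{thm:mass} for $D \geq 512$]
Let $\mu$ be the mean number of pairs of roots. A lattice that is not sparse has at least two pairs, and a full lattice has at least $25$. Proposition \ref{prop:inequality} and \eqref{eq:eps} then give
\[
\mu \geq 2(1 - g) + 23 \theta \geq 2 - 4.2 \eps > 1.97 .
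\]

On the other hand, $\# \mc A[a] \leq \min(D, a^{m-12})$ because $u \geq 12$. It follows that
\[
a^{1 - m/2} \, \# \mc A[a] \, D^{-1/2} \leq \min \big( a^{-23/2} D^{1/2}, \, a^{-5} \big).
\]
Summing \eqref{eq:roots} over $a$, we get
\[
\mu \leq 35.37 \Big( D^{-1/2} + \min \big( 0.000349 \, D^{1/2}, \ \zeta(5) - 1 \big) \Big).
\]
For $2^9 \leq D \leq 2^{13}$ use the first term of the minimum. The resulting bound is convex in $D^{1/2}$, and it is less than $1.85$ at both endpoints. For $D \geq 2^{13}$ the second term gives $\mu < 1.7$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass} for $D < 512$]
Here $\mc A$ has $2$-rank at most $8$ and $p$-rank at most $5$ for odd $p$. The rank of the form mod $2$ is even, so $u \geq 18$. We bound the probability that each of (i)--(iv) fails.

Let $\ell$ be the probability that (ii) fails. Then $K$ has a root with $Q(r) \geq 2$, or $K^*$ has a vector of norm $1/2$ with class in $\mc A[2]$. By \eqref{eq:roots} and Lemma \ref{lem:siegel},
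\[
\ell \leq \beta_m D^{1/2}, \qquad \textrm{where} \quad \beta_m = c_m \Big( 4^{1 - m/2} + \sum_{a \geq 2} a^{1 - m/2} \Big).
\]
If we instead estimate the term $a = 2$ using $\# \mc A[2] D^{-1/2} \leq (\# \mc A[2])^{1/2} \leq 2^{m/2 - 9}$, we obtain
\begin{equation}\label{eq:ell}
\ell \leq 35.37 \big( 2^{-8} + 3.6 \cdot 10^{-6} \sqrt{512} \, \big) < 0.142 .
\end{equation}

Suppose that (ii) holds and $K$ is full. In a simply laced root system, passing to the roots orthogonal to a given root lowers the rank by at most two. Thus $K$ contains at least $8m(m-2)(m-4)$ ordered triples of orthogonal roots of norm $2$. Their Gram matrix has determinant $8$. Setting $v_m = 1.02 \, V_m V_{m-1} V_{m-2}$, we find that
\[
\theta \leq \ell + \frac{v_m \, 8^{(m-4)/2}}{8m(m-2)(m-4)} \, D^{-3/2}.
\]

If (ii) holds and (iii) fails, then $K$ contains a root system $A_3$. This gives at least $48$ triples whose Gram matrix is the Cartan matrix of $A_3$, which has determinant $4$. The probability of this event is at most $v_m 2^{m-4} D^{-3/2}/48$.

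If (ii) and (iii) hold and (iv) fails, then the Weyl group and $-1$ move $\omega + \omega'$ to $18$ vectors of $K^*$. Each has norm $4/3$, has class in $\mc A[3]$, and has inner product $1$ with at least four roots. We obtain $72$ pairs with a fixed Gram matrix of determinant $5/3$. Since $\# \mc A[3] \leq D$, this event has probability at most
\[
\frac{1.02}{72} \, V_m V_{m-1} (5/3)^{(m-3)/2} < 0.005 .
\]

Now $1 - g$ is at most the sum of $\theta$, $\ell$, and the last two probabilities. Combining this with Proposition \ref{prop:inequality} and \eqref{eq:eps} gives
\begin{equation}\label{eq:final}
1 \leq b_m D^{-3/2} + 4.1 \, \ell + 0.02,
\end{equation}
where
\[
b_m = v_m \left( \frac{3.1 \cdot 8^{(m-4)/2}}{8m(m-2)(m-4)} + \frac{2^{m-4}}{48} \right) \leq 14 .
\]
For $D \geq 128$, the right side of \eqref{eq:final} is less than $0.62$ by \eqref{eq:ell}. For $D \leq 128$ it is at most
\[
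F_m(D) = b_m D^{-3/2} + 4.1 \, \beta_m D^{1/2} + 0.02 ,
\]
which is convex in $D^{1/2}$. The following table gives upper bounds for $b_m$, $\beta_m$, and $F_m(D_0)$.
\[
\begin{array}{c|cccc}
m & 25 & 26 & 27 & \geq 28 \\ \hline
b_m & 14.0 & 4.53 & 1.40 & 0.41 \\
\beta_m & 0.0124 & 0.0063 & 0.0063 & 0.0063 \\
D_0 & 8 & 3 & 2 & 1 \\
F_m(D_0) & 0.79 & 0.94 & 0.56 & 0.46
\end{array}
\]
In every column $F_m(128) < 0.61$, so \eqref{eq:final} forces $D < D_0$. The $2$-rank of $\mc A$ has the parity of $m$, and an even unimodular definite lattice has rank divisible by $8$. Hence $D$ is even when $m$ is odd, and $D \geq 3$ when $m = 26$. Only $m = 25$ and $D \in \{2,4,6\}$ remain.
\end{proof}


\section{The three remaining lattices}\label{sec:leech}

Suppose that $m = 25$ and $D \in \{2,4,6\}$. Then $\mc A$ is cyclic. There are two nondegenerate finite quadratic forms on $\Z/2$, four on $\Z/4$, and four on $\Z/6$, and in each case they have distinct signatures modulo $8$. So the genus of $K$ is determined by $D$, and it contains $\Lam \oplus \langle D \rangle$, where $\Lam$ is the Leech lattice. The following proposition therefore completes the proof of Theorem \ref{thm:main}. The lattice $K'$ that appears in its proof for $d = 1$ is one of the $25$-dimensional lattices of determinant $2$ found by Borcherds \cite{Borcherds85}.

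\begin{prop}\label{prop:leech}
If $L = U \oplus \Lam \oplus \langle 2d \rangle$ with $d \geq 1$, then $E = 0$.
\end{prop}

\begin{proof}
Let $e \in P$ be a cusp with $K = \Lam \oplus \Z r$ and $(r,r) = 2d$. Coroots have norm $2$ or at most $1$, and $\Lam$ is unimodular with minimum $4$. Thus $R = \{\pm r\}$, and $E \subseteq \Q e + \Q r$ by Lemma \ref{lem:nikulin}.

Choose $\xi \in \Lam$ of norm $6$ if $d$ is odd and of norm $8$ if $d$ is even. If $\xi' \in \xi + 2\Lam$ and $\xi' \neq \pm \xi$, then the parallelogram law gives $(\xi', \xi') + (\xi, \xi) \geq 16$. So $\xi$ is shortest in its class modulo $2\Lam$, and it is unique up to sign when it has norm $6$. The vector $x = \xi + r$ is admissible, and $x + 2K$ has minimum $(\xi, \xi) + 2d \geq 8$. By Lemma \ref{lem:inP}, the cusp $e' = e[x]$ lies in $P$. Since $(x/2, r^\vee) = 1$, it lies on one of the two walls of $P$ through $e$. Let $s$ be the simple root of that wall.

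We now find the roots of $K' = K_{e'}$. Choose $x' \in x + 2\Lam$ with $Q(x') \in 4\Z$, taking $x' = x$ if $d = 1$. Subtracting multiples of $e_{x'}$ and projecting to $K \otimes \Q$ identifies $K'$ with
\[
K_x + \Z \, x'/2, \qquad \textrm{where} \quad K_x = \{ z \in K : (z, x) \in 2\Z \}.
\]
The vector $r$ is a root of $K'$, and $(x'/2, r^\vee) = 1$. Any coroot of $K'$ lies in $K_x^* = K^* \cup (K^* + x/2)$. The coroots in $K^*$ are multiples of $r$. A coroot in $K^* + x/2$ has a component of norm at least $3/2$ in $\Lam \otimes \Q$, so it is a vector of norm $2$ in $K'$. It then lies in $K + x/2$, which forces $d = 1$ and leaves only the vectors $(\pm \xi \pm r)/2$. Thus the root system of $K'$ is $\{\pm r\}$ if $d \geq 2$, and it has type $A_2$ if $d = 1$.

In particular $e'$ is not full, so $E$ is orthogonal to $e'$. Suppose that $E \neq 0$. Then $E = \Q s$. As $H$ permutes the simple roots and preserves $E$, it fixes $s$, which defines a wall of the alcove at $e'$.

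However, no wall of that alcove is fixed by all the elements $\tau_k \in H$ with $k \in K'$. If $d \geq 2$, then $k = x'/2$ exchanges the two walls. If $d = 1$, then $K'$ has determinant $2$, so $A_2$ is not an orthogonal summand of $K'$. Some $k$ therefore projects outside the root lattice, and $\tau_k$ permutes the three walls cyclically. This contradiction proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
Proposition \ref{prop:inequality} also holds for $\II_{25,1}$, where it gives no contradiction. The only cusp that is not full is the Leech cusp, and it carries a tiny fraction of the mass. We have not classified the reflective lattices of rank at most $26$. In particular, we do not know whether every reflective lattice of rank $26$ has its isometry group commensurable with that of $\II_{25,1}$.
\end{rem}


\end{document}
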